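\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{problem}[theorem]{\bf Problem}
\newtheorem{prop}[theorem]{\bf Proposition}

\title{Perfect powers near powers of two and rational approximations to radicals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give effective lower bounds for the distance from $2^m$ to a perfect power $x^n$. Bounds of the form $2^{cm}$ with a sizeable constant $c$ are known for squares, by work of Beukers from 1981, and for cubes. We obtain such a bound for all exponents: if $x^n\ne2^m$ and $m$ exceeds an effectively computable absolute constant, then $|x^n-2^m|>2^{m/12}$. The proof estimates an interpolation determinant by means of the strong Szeg\H{o} theorem and the dual Cauchy identity. The same estimate lowers Liouville's exponent for $\sqrt[n]{2}$ effectively by at least $1/4$ for every $n\ge6$, and makes Thue's exponent $n/2+1$ effective for $\sqrt[n]{a/b}$ whenever $a>b$ and $n\ge130\log a$.
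\end{abstract}

\section{Introduction}

Let $\theta$ be a real number. We call $\mu$ an \emph{effective exponent} for $\theta$ if there is an effectively computable $y_0$ such that
\begin{equation}\label{eq:exponent}
\Bigl|\theta-\frac xy\Bigr|>y^{-\mu}
\end{equation}
for all integers $x$ and $y\ge y_0$. If $\theta$ is algebraic of degree $n\ge2$, then every $\mu>n$ is an effective exponent, by Liouville's theorem. Thue obtained \eqref{eq:exponent} for $\mu>n/2+1$ and Roth for $\mu>2$. Ridout \cite{Ridout} obtained it for $\mu>1$ when $y$ is a power of $2$, which for $\theta=2^{r/n}$ is a lower bound for $|x^n-2^m|$. In these three theorems $y_0$ is not effective.

In 1981, Beukers \cite{Beukers} proved the effective bound $|x^2-2^m|\gg2^{m/10}$ for $x^2\ne2^m$, and applied it to the generalized Ramanujan--Nagell equation. Bauer and Bennett \cite{BB02} raised $1/10$ to $0.26$. They also proved \cite{BB18} that $|x^3-2^m|\ge x^{4/3}$ unless $x^3=2^m$ or $(x,m)=(5,7)$. For very large $n$, bounds of similar strength follow from linear forms in two logarithms \cite{Laurent}. For the prime exponents in between, starting with $n=5$, Feldman's theorem \cite{Feldman} gives an effective bound $2^{cm}$, but the constant $c$ it provides is extremely small. We are not aware of any earlier bound of Beukers' quality in this range, and so we consider the following problem.

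\begin{problem}[Beukers' bound for all exponents]\label{prob:main}
Find an explicit $c>0$, comparable with the constants known for squares and cubes, such that $|x^n-2^m|>2^{cm}$ for every perfect power $x^n\ne2^m$, once $m$ exceeds an effectively computable bound.
\end{problem}

Our first main result solves Problem~\ref{prob:main} with $c=1/12$.

\begin{theorem}\label{thm:powers}
There is an effectively computable absolute constant $m_0$ such that
\[
|x^n-2^m|>2^{m/12}
\]
for all integers $x\ge1$, $n\ge2$ and $m\ge m_0$ with $x^n\ne2^m$.
\end{theorem}

For prime exponents $n\ge7$, we do not need the denominator $y$ in \eqref{eq:exponent} to be a power of $2$. In this stronger form the method applies to the roots of any positive rational number.

\begin{theorem}\label{thm:radicals}
Let $a>b\ge1$ be coprime integers, let $n$ and $r$ be coprime positive integers, and let $\theta=(a/b)^{r/n}$. Each of the following is an effective exponent for $\theta$:
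\begin{enumerate}[\rm(a)]
\item $9n/10$, if $n\ge30\log a$;
\item $n/2+1$, if $n\ge130\log a$;
\item $\sqrt{n\log a}\,\bigl(\log(n/\log a)+3\bigr)$, if $n\ge46\log a$;
\item $n-1/4$, if $a/b=2$ and $n\ge6$.
\end{enumerate}
\end{theorem}

Better values are available in individual cases. For instance, $6.42$, $9.6$ and $12.25$ are effective exponents for $\sqrt[7]{2}$, $\sqrt[13]{2}$ and $\sqrt[19]{2}$, respectively; see Table~\ref{table}. Since $|ax^n-by^n|\ge bx^n|\sqrt[n]{a/b}-y/x|$, part (a) has the following consequence for binomial Thue equations.

\begin{corollary}
Let $a>b\ge1$ be coprime and let $n\ge30\log a$. There is an effectively computable $C=C(a,n)>0$ such that $|ax^n-by^n|\ge C\max\{x,y\}^{n/10}$ for all positive integers $x$ and $y$.
\end{corollary}

Let us compare these results with earlier work on radicals. The hypergeometric method gave Baker \cite{Baker} an effective exponent below $3$ for $\sqrt[3]{2}$, later improved by Chudnovsky \cite{Chudnovsky} and made explicit in nearly the same strength by Voutier \cite{Voutier}. This method, the related approach of Bombieri and Mueller \cite{BM}, and Bennett's simultaneous Pad\'e approximations \cite{Bennett} all need a radicand close to $1$. Calegari, Dimitrov and Tang \cite{CDT} recently obtained effective exponents for roots of high order from arithmetic holonomy bounds.

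Linear forms in logarithms apply to every radicand, and they beat Theorem~\ref{thm:radicals}(c) when $n/\log a$ is very large. Their standard form, quoted in Theorem~\ref{thm:known}(c), says nothing about Problem~\ref{prob:main} for $n\le2520$. Careful tuning lowers thresholds of this kind to some hundreds; for the equation $x^2-2=y^p$, Katz and Pratt \cite{KP} reached $p>911$. Lombardo \cite{Lombardo} has since applied interpolation determinants directly to the equations $x^2-D=y^p$. That paper is the closest recent work in spirit. We use none of its results and have not compared its estimates with ours.

Our determinant is a special case of the interpolation determinant of Laurent, Mignotte and Nesterenko \cite{LMN,Laurent}, and Lemma~\ref{lem:nonzero} is a special case of their zero lemma. The idea of extracting additional common prime factors is familiar from Chudnovsky's work \cite{Chudnovsky}. Our contribution is the upper bound in Lemma~\ref{lem:upper}, which replaces the usual Schwarz lemma, together with the arithmetic estimates that go with it.

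Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:det} estimates the determinant and deduces two numerical criteria. Theorem~\ref{thm:radicals} is proved in Section~\ref{sec:radicals} and Theorem~\ref{thm:powers} in Section~\ref{sec:powers}. Section~\ref{sec:remarks} records what the method does not reach.

\section{Preliminaries}\label{sec:prelim}

We write $u_+=\max\{u,0\}$, and $v_\ell$ for the $\ell$-adic valuation. For a finite set $X$ of real numbers, $V(X)$ is the product of $|u-v|$ over the two-element subsets $\{u,v\}$ of $X$. Put $G(i)=\prod_{0\le d<i}d!$. If $X$ consists of $i$ integers, then $G(i)$ divides $V(X)$. By Stirling's formula,
\begin{equation}\label{eq:G}
\log G(i)=\tfrac12i^2\bigl(\log i-\tfrac32\bigr)+O\bigl(i\log(i+2)\bigr).
\end{equation}

Our first tool bounds Hankel determinants. An empty determinant is $1$.

\begin{lemma}\label{lem:szego}
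Let $\varrho>0$, let $s\ge0$ be an integer, and let $w$ be a continuous function on the circle $z=\varrho e^{\mathrm i\varphi}$ such that
\[
|z^{2s}w(z)|=e^{f(\varphi)},\qquad f(\varphi)=\sum_{l\ge1}a_l\cos l\varphi,
\]
where the real numbers $a_l$ decay exponentially. Let $h_u=\frac1{2\pi\mathrm i}\oint z^uw(z)\,dz$. Then
\[
\bigl|\det(h_{u+v})_{0\le u,v<s}\bigr|\le\varrho^{-s^2}\exp\Bigl(\frac14\sum_{l\ge1}la_l^2\Bigr).
\]
\end{lemma}

\begin{proof}
By Heine's formula, the determinant equals
\[
\frac1{s!}\oint\cdots\oint\prod_{u<v}(z_u-z_v)^2\prod_{u=1}^s\frac{w(z_u)\,dz_u}{2\pi\mathrm i}.
\]
Taking absolute values inside the integral bounds this by $\varrho^{s(s-1)+s-2s^2}\mathcal T_s$, where $\mathcal T_s$ is the $s\times s$ Toeplitz determinant with symbol $e^f$. As $f$ is real with mean zero, Szeg\H{o}'s theorem gives $\mathcal T_{s+1}/\mathcal T_s\ge1$. By the strong Szeg\H{o} theorem, $\mathcal T_s$ tends to $\exp(\frac14\sum la_l^2)$. Hence $\mathcal T_s$ is at most this limit. See \cite[Chapters 2 and 6]{Simon} for both theorems.
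\end{proof}

The second tool bounds a product of two complementary Vandermonde determinants.

\begin{lemma}\label{lem:cauchy}
Let $I$ be an $i$-subset of $\{0,1,\dots,2T-1\}$ with complement $I^c$, and let $D=\sum_{d\in I}(d-T+\frac12)$. Then
\[
V(I)V(I^c)\le G(i)\,G(2T-i)\,2^{i(2T-i)}\exp(-2D^2/T^2).
\]
\end{lemma}

\begin{proof}
Let $N=i(2T-i)\le T^2$. Write $I=\{\lambda_u+i-u\mid1\le u\le i\}$, where $\lambda$ is a partition inside the $i\times(2T-i)$ rectangle. Then $|\lambda|=N/2+D$. By Weyl's dimension formula, $V(I)=G(i)s_\lambda(1^i)$ and $V(I^c)=G(2T-i)s_{\lambda'}(1^{2T-i})$, where $s_\lambda$ is a Schur polynomial and $\lambda'$ is the conjugate partition. The dual Cauchy identity \cite[I.4]{Macdonald} gives
\[
\sum_\lambda q^{|\lambda|}s_\lambda(1^i)s_{\lambda'}(1^{2T-i})=(1+q)^N.
\]
Therefore $V(I)V(I^c)\le G(i)G(2T-i)\binom N{N/2+D}$. By Hoeffding's inequality, the binomial coefficient is at most $2^N\exp(-2D^2/T^2)$.
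\end{proof}

Squares, cubes and very large exponents are covered by the following known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}[\rm(a)]
\item {\rm(Bauer--Bennett \cite{BB02})} There is an effectively computable $C>0$ such that $|\sqrt2-x/y|>Cy^{-1.48}$ whenever $x$ is an integer and $y$ is a power of $2$.
\item {\rm(Voutier \cite[Corollary 2.2]{Voutier})} If $\theta\in\{\sqrt[3]2,\sqrt[3]4\}$, then $|\theta-x/y|>\frac14y^{-2.4325}$ for all integers $x$ and $y\ge1$.
\item {\rm(Laurent \cite[Corollary 2]{Laurent})} Let $m,n,x$ be positive integers, where $x\ge3$ is not a power of $2$. Then
\[
\log|n\log x-m\log2|\ge-25.2\,(\log x)\max\Bigl\{\log\Bigl(n+\frac m{\log x}\Bigr)+0.38,\,10\Bigr\}^2.
\]
\end{enumerate}
\end{theorem}

\section{An interpolation determinant}\label{sec:det}

Fix $a,b,n,r$ and $\theta$ as in Theorem~\ref{thm:radicals}, with $n\ge2$, and put $\alpha=a/b$ and $\omega=\log\alpha$. Fix also an integer $H$ and a real number $\beta$ such that
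\begin{equation}\label{eq:standing}
2\le H\le n,\qquad0<\beta<1,\qquad\beta^5H^2\ge3\omega^2.
\end{equation}
Define
\[
\kappa=\frac{\lfloor H^2/4\rfloor}H,\qquad\mu=\frac{2\kappa}{1-\beta},\qquad\mathcal L=\log\frac{\sqrt8\,\beta H}\omega>0,
\]
\[
\Phi=\beta^2\Bigl(\mathcal L-\frac12\Bigr)+\frac{\beta^4}{12},\qquad P=2\beta\mathcal L+\frac{\beta^3}3+\frac{\beta^5}{10}.
\]
Throughout this section we suppose that $y$ is large and $|\theta-x/y|\le y^{-\mu}$. All error terms refer to $y\to\infty$. They depend only on the fixed data, and they are effective.

Write $x/y=\theta e^t$. Choose an even integer $J$ such that $T:=HJ/2$ satisfies $PT=\mu\log y+O(1)$. Then
\begin{equation}\label{eq:t}
t=O(e^{-PT}),\qquad\log x=\log y+O(1)=O(T).
\end{equation}
Let $K_J$ be the set of integers $0\le k<nJ$ of the form $k=rc_k+nj_k$, where $c_k,j_k\in\mathbb Z$ and $0\le c_k<H$. This representation is unique, and $|K_J|=2T$. For each value of $c_k$, the numbers $j_k$ run through $J$ consecutive integers, the least of which is $O(1)$. Put
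\[
Y_k=(x/y)^{c_k}\alpha^{j_k}=\exp(\omega k/n+c_kt).
\]

\begin{lemma}\label{lem:nonzero}
There is a set $S\subset K_{J+1}$ of size $2T$ such that the determinant $\Delta$ with rows
\[
(1,k,\dots,k^{T-1},\,Y_k,kY_k,\dots,k^{T-1}Y_k),\qquad k\in S,
\]
is nonzero.
\end{lemma}

\begin{proof}
Suppose that $Q$ and $R$ are polynomials of degree less than $T$ with $Q(k)+R(k)Y_k=0$ for all $k\in K_{J+1}$. We must show that $Q=R=0$. Since $Y_{k+n}=\alpha Y_k$, the polynomial
\[
Q(X+n)R(X)-\alpha Q(X)R(X+n)
\]
vanishes on $K_J$. Its degree is less than $|K_J|$, so it is zero. As $\alpha\ne1$, comparing leading coefficients gives $Q=0$ or $R=0$. The other polynomial then vanishes on $K_{J+1}$ and is zero as well.
\end{proof}

Fix such a set $S$. It differs from $K_J$ in $O(1)$ elements.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have
\[
\log|\Delta|\le T^2\Bigl(\log T-\frac32+\log\frac{2n}H+\frac\omega H-\Phi\Bigr)-2\kappa T\log y+O(T\log T).
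\]
\end{lemma}

\begin{proof}
Let $k_0<\dots<k_{2T-1}$ be the elements of $S$. Then $k_d=nd/H+O(1)$, and their mean is $\bar k=nT/H+O(1)$. Put $\xi_d=\omega(k_d-\bar k)/n$, so that
\begin{equation}\label{eq:xi}
\sum_d\xi_d=0,\qquad\xi_d=\frac\omega H\Bigl(d-T+\frac12\Bigr)+O(1).
\end{equation}
By \eqref{eq:t}, $Y_{k_d}=e^{\omega\bar k/n}e^{\xi_d}(1+\delta_d)$ with $\delta_d=O(e^{-PT})$. Column operations and multilinearity in the rows give
\begin{equation}\label{eq:expand}
\Delta=\Bigl(\frac n\omega\Bigr)^{T(T-1)}e^{T\omega\bar k/n}\sum_I\Delta_I\prod_{d\in I}\delta_d.
\end{equation}
Here $I$ runs through the subsets of $\{0,\dots,2T-1\}$. Row $d$ of $\Delta_I$ is $(\xi_d^\lambda\mid\xi_d^\lambda e^{\xi_d})_{\lambda<T}$ if $d\notin I$, and $(0\mid\xi_d^\lambda e^{\xi_d})_{\lambda<T}$ if $d\in I$. Clearly $\Delta_I=0$ if $|I|>T$. We therefore let $|I|=T-s$ with $0\le s\le T$, and put $\sigma=s/T$.

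\smallskip
\noindent\textbf{Step 1: reduction to a Hankel determinant.}
Let $\xi_I=\{\xi_d\mid d\in I\}$ and $\pi_I(z)=\prod_{d\in I}(z-\xi_d)$, and use the same notation for $I^c$. Put $\varrho=\sqrt2\,\beta T$. By \eqref{eq:xi} and \eqref{eq:standing},
\begin{equation}\label{eq:epsilon}
\max_d\frac{\xi_d^2}{\varrho^2}=\epsilon+O(1/T),\qquad\text{where }\epsilon:=\frac{\omega^2}{2\beta^2H^2}\le\frac{\beta^3}6.
\end{equation}
Thus the circle $|z|=\varrho$ encloses all the $\xi_d$. Let $h_u$ be as in Lemma~\ref{lem:szego} for the function $w(z)=e^z\pi_I(z)/\pi_{I^c}(z)$. We claim that
\begin{equation}\label{eq:hankel}
|\Delta_I|=V(\xi_I)V(\xi_{I^c})\exp\Bigl(\sum_{d\in I}\xi_d\Bigr)\bigl|\det(h_{u+v})_{0\le u,v<s}\bigr|.
\end{equation}

In the last $T$ columns, replace the monomials by the monic polynomials $z^\lambda$ $(\lambda<|I|)$ and $z^v\pi_I(z)$ $(v<s)$. The rows in $I$ are then supported on $|I|$ columns, and they contribute the factor $V(\xi_I)\exp(\sum_{d\in I}\xi_d)$. There remains the matrix of values on $\xi_{I^c}$ of the $T+s$ functions $z^\lambda$ $(\lambda<T)$ and $z^v\pi_I(z)e^z$ $(v<s)$.

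Multiply this matrix on the left by $\bigl(\xi_d^u/\pi_{I^c}'(\xi_d)\bigr)_{u<T+s,\,d\in I^c}$, whose determinant is $\pm1/V(\xi_{I^c})$. By the residue theorem, the entry of the product in row $u$ and in the column of a function $F$ is
\[
\frac1{2\pi\mathrm i}\oint\frac{z^uF(z)}{\pi_{I^c}(z)}\,dz.
\]
For $F=z^\lambda$ this is $0$ if $u+\lambda<T+s-1$, and $1$ if $u+\lambda=T+s-1$. So the first $T$ columns vanish in the rows $u<s$, and form a block of determinant $\pm1$ in the other rows. The complementary block is $(h_{u+v})_{u,v<s}$. This proves \eqref{eq:hankel}.

\smallskip
\noindent\textbf{Step 2: the Hankel determinant.}
Let $p_l=\sum_{d\notin I}\xi_d^l-\sum_{d\in I}\xi_d^l$. On the circle we have $z^{2s}w(z)=\exp\bigl(z+\sum_{l\ge1}p_l/(lz^l)\bigr)$. Hence Lemma~\ref{lem:szego} applies with $a_1=\varrho+p_1/\varrho$ and $a_l=p_l/(l\varrho^l)$ for $l\ge2$, and
\[
\frac14\sum_{l\ge1}la_l^2=\frac{\beta^2T^2}2+\frac{p_1}2+\sum_{l\ge1}\frac{p_l^2}{4l\varrho^{2l}}.
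\]
By \eqref{eq:xi}, $p_1=-2\sum_{d\in I}\xi_d$, so the term $p_1/2$ cancels the exponential in \eqref{eq:hankel}. Moreover $p_1=-2\omega D/H+O(T)$, where $D=O(T^2)$ is as in Lemma~\ref{lem:cauchy}. Thus
\[
\frac{p_1^2}{4\varrho^2}=\frac{\epsilon D^2}{T^2}+O(T).
\]
For $l\ge2$ we use $|p_l|\le2T\max_d|\xi_d|^l$. By \eqref{eq:epsilon},
\[
\sum_{l\ge2}\frac{p_l^2}{4l\varrho^{2l}}\le\frac{\epsilon^2T^2}{2(1-\epsilon)}+O(T)\le\frac{\beta^6T^2}{60}+O(T).
\]
Altogether,
\begin{equation}\label{eq:step2}
\log\frac{|\Delta_I|}{V(\xi_I)V(\xi_{I^c})}\le T^2\Bigl(\frac{\beta^2}2+\frac{\beta^6}{60}-\sigma^2\log(\sqrt2\,\beta T)\Bigr)+\frac{\epsilon D^2}{T^2}+O(T).
\end{equation}

\smallskip
\noindent\textbf{Step 3: the Vandermonde factors.}
By \eqref{eq:xi}, $|\xi_d-\xi_{d'}|\le\frac\omega H|d-d'|\exp\bigl(O(1/|d-d'|)\bigr)$ for $d\ne d'$. Therefore
\[
\log\bigl(V(\xi_I)V(\xi_{I^c})\bigr)\le(1+\sigma^2)T^2\log\frac\omega H+\log\bigl(V(I)V(I^c)\bigr)+O(T\log T).
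\]
We apply Lemma~\ref{lem:cauchy} with $i=(1-\sigma)T$, together with \eqref{eq:G} and the inequality
\[
\frac{(1+\sigma)^2\log(1+\sigma)+(1-\sigma)^2\log(1-\sigma)}2\le\frac{3\sigma^2}2-\frac{\sigma^4}{12}-\frac{\sigma^6}{60}.
\]
This inequality holds because all further terms of the Taylor series of its left side are negative. We find that $\log\bigl(V(\xi_I)V(\xi_{I^c})\bigr)$ is at most
\[
T^2\Bigl(\log\frac{2\omega T}H-\frac32+\sigma^2\log\frac{\omega T}{2H}-\frac{\sigma^4}{12}-\frac{\sigma^6}{60}\Bigr)-\frac{2D^2}{T^2}+O(T\log T).
\]

\smallskip
\noindent\textbf{Step 4: the largest term.}
Add the last bound to \eqref{eq:step2}, and use $\epsilon<2$ and $\delta_d=O(e^{-PT})$. This gives
\[
\log\Bigl|\Delta_I\prod_{d\in I}\delta_d\Bigr|\le T^2\Bigl(\log\frac{2\omega T}H-\frac32+\psi(\sigma)\Bigr)+O(T\log T),
\]
where
\[
\psi(\sigma)=\frac{\beta^2}2+\frac{\beta^6}{60}-\mathcal L\sigma^2-\frac{\sigma^4}{12}-\frac{\sigma^6}{60}-P(1-\sigma).
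\]
The function $\psi$ is concave, and $\psi'(\beta)=0$ by the definition of $P$. Hence $\psi(\sigma)\le\psi(\beta)=-\Phi-P(1-\beta)$. Finally, $P(1-\beta)T^2=2\kappa T\log y+O(T)$, and the sum in \eqref{eq:expand} has $4^T$ terms. The lemma follows.
\end{proof}

\subsection{A common factor}

Laplace expansion along the last $T$ columns gives
\begin{equation}\label{eq:laplace}
\Delta=\sum_{U\subset S,\ |U|=T}\pm V(U)V(S\setminus U)\prod_{k\in U}Y_k.
\end{equation}
Let $\Gamma$ be the greatest common divisor of the integers $V(U)V(S\setminus U)$. It is a multiple of $G(T)^2$. For small $n$ we need two further factors.

Let $q(d)$ be the probability that two independent, uniformly chosen elements of $\{0,\dots,H-1\}$ are congruent modulo $d$. Put
\[
g_1=\sum_{\ell^v\parallel n}\Bigl(q(\ell)+\dots+q(\ell^{v-1})+\frac{\ell\,q(\ell^v)-1}{\ell-1}\Bigr)\log\ell,
\]
where $\ell$ runs through the prime divisors of $n$. Since $q(d)\ge1/d$, we have $g_1\ge0$. If $n$ is prime, then $g_1=\frac{n-H}{H(n-1)}\log n$.

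Let $B(d)$ be the number of residues $c$ modulo $n$ such that $c$, $c+d$ and $c+2d$ all lie in $\{0,\dots,H-1\}$ modulo $n$. Let $\bar B$ be the mean of $B(d)$ over $d\in(\mathbb Z/n\mathbb Z)^\times$, and put
\[
g_2=\frac{\bar B(n-H)^2}{nH^2},\qquad g=g_1+g_2.
\]

\begin{lemma}\label{lem:gcd}
We have $\log\Gamma\ge T^2\bigl(\log T-\frac32+g\bigr)-o(T^2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:G}, it suffices to show that $\log(\Gamma/G(T)^2)\ge gT^2-o(T^2)$. The valuation $v_\ell\bigl(V(U)V(S\setminus U)\bigr)$ is the sum over $e\ge1$ of the number of pairs in $S$ that are congruent modulo $\ell^e$ and are not separated by $U$. A residue class containing $N$ elements of $S$ supplies at least $N^2/4-N/2$ such pairs, and also at least $(N-2)_+$ of them.

First let $\ell^v\parallel n$. Put $q_e=q(\ell^e)$ for $e\le v$, and $q_e=\ell^{v-e}q(\ell^v)$ for $e>v$. For fixed $e$, the class sizes modulo $\ell^e$ satisfy $\sum N^2=4q_eT^2+O(T)$. Hence $v_\ell(\Gamma)\ge T^2\sum_{e\ge1}q_e-o(T^2)$. On the other hand, $v_\ell(G(T)^2)\le T^2/(\ell-1)$. These primes therefore contribute at least $g_1T^2-o(T^2)$.

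Next let $\ell$ be a prime with $T<\ell<nT/H$, so that $\ell\nmid nG(T)$. The bound $(N-2)_+$ shows that $v_\ell(\Gamma)$ is at least the number of $k$ with $k,k+\ell,k+2\ell\in S$. This number is $B(d)(J-2\ell/n)+O(1)$, where $rd\equiv\ell\pmod n$. By the prime number theorem for progressions with the fixed modulus $n$, which is effective, these primes contribute at least
\[
\bar B\int_T^{nT/H}\Bigl(\frac{2T}H-\frac{2u}n\Bigr)du-o(T^2)=g_2T^2-o(T^2).\qedhere
\]
\end{proof}

\subsection{Two criteria}

\begin{prop}\label{prop:general}
Assume \eqref{eq:standing}. If
\begin{equation}\label{eq:criterion}
\Phi+g>\log\frac{2n}H+\frac{\log ab}{2H},
\end{equation}
then $\mu$ is an effective exponent for $\theta$.
\end{prop}

\begin{proof}
Let $c_-$ and $c_+$ be the least and greatest values of $\sum_{k\in U}c_k$ over the $T$-subsets $U$ of $S$. Define $j_-$ and $j_+$ in the same way. Then
\[
c_+-c_-=\lfloor H^2/4\rfloor J+O(1)=2\kappa T+O(1),
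\]
\[
j_-=\frac{T^2}{2H}+O(T),\qquad j_+=\frac{3T^2}{2H}+O(T).
\]
Every term of \eqref{eq:laplace} is an integer multiple of $\Gamma x^{c_-}y^{-c_+}a^{j_-}b^{-j_+}$. Since $\Delta\ne0$, Lemma~\ref{lem:gcd} and \eqref{eq:t} give
\[
\log|\Delta|\ge T^2\Bigl(\log T-\frac32+g+\frac{\log a-3\log b}{2H}\Bigr)-2\kappa T\log y-o(T^2).
\]
Now $\log a-3\log b=2\omega-\log ab$. By \eqref{eq:criterion}, this contradicts Lemma~\ref{lem:upper} once $y$ exceeds an effectively computable bound.
\end{proof}

When $a$ and $y$ are essentially powers of the same prime, their contributions to the denominator partly cancel.

\begin{prop}\label{prop:restricted}
Assume \eqref{eq:standing} with $H=3$. Let $a$ be a power of $2$, let $A=\log a$, and let $y_1$ be a fixed positive integer. If
\begin{equation}\label{eq:restricted}
\Phi+g>\log\frac{2n}3+\frac{\log b}6+\frac A{18}+\frac1A\Bigl(\frac A3-\frac P\mu\Bigr)_+^2,
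\end{equation}
then \eqref{eq:exponent} holds for all integers $x$ and all $y=2^ey_1$ with $e$ beyond an effectively computable bound.
\end{prop}

\begin{proof}
Put $h=e\log2=PT/\mu+O(1)$ and $z_k=j_kA-c_kh$. Then $Y_k=(x/y_1)^{c_k}b^{-j_k}\exp(z_k)$, and $\exp(z_k)$ is an integral power of $2$. Let $Z$ be the least value of $\sum_{k\in U}z_k$ over the $T$-subsets $U$ of $S$. Every term of \eqref{eq:laplace} is an integer multiple of $\Gamma x^{c_-}y_1^{-c_+}b^{-j_+}\exp(Z)$.

Here $J=2T/3$. Let $M=AJ/2=AT/3$. For every $k$ we have $z_k\ge(M-h)-(M-h-z_k)_+$, and so
\[
Z\ge T(M-h)-\sum_{k\in S}(M-h-z_k)_+.
\]
Up to $O(T)$, the elements with $c_k=0$, $1$ and $2$ contribute
\[
\frac{(M-h)_+^2}{2A},\qquad\frac{M^2}{2A}\qquad\text{and}\qquad hJ+\frac{(M-h)_+^2}{2A}
\]
to the last sum, respectively. Thus
\[
Z\ge\frac{5AT^2}{18}-\frac{5hT}3-\frac{(M-h)_+^2}A+O(T).
\]
Also $c_-=T/3+O(1)$, $j_+=T^2/2+O(T)$ and $\kappa=2/3$. Since $\Delta\ne0$, Lemma~\ref{lem:gcd} shows that $\log|\Delta|$ is at least
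\[
T^2\Bigl(\log T-\frac32+g+\frac{5A}{18}-\frac{\log b}2-\frac1A\Bigl(\frac A3-\frac P\mu\Bigr)_+^2\Bigr)-2\kappa T\log y-o(T^2).
\]
As $\omega/H=(A-\log b)/3$, this and \eqref{eq:restricted} contradict Lemma~\ref{lem:upper} for large $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:radicals}}\label{sec:radicals}

We first put the criterion in a form that does not involve $b$.

\begin{lemma}\label{lem:uniform}
Let $2\le H\le n$, $0<\beta<1$ and $0<\eta\le H/\log a$. If $\beta^5\eta^2\ge3$ and
\begin{equation}\label{eq:uniform}
\beta^2\log\bigl(\sqrt{8/e}\,\beta\eta\bigr)+\frac{\beta^4}{12}>\log\frac{2n}H+\frac1{2\eta},
\end{equation}
then $H/(2-2\beta)$ is an effective exponent for $\theta$.
\end{lemma}

\begin{proof}
Since $\omega\le\log a\le H/\eta$, condition \eqref{eq:standing} holds. We have
\[
\Phi-\frac{\log ab}{2H}=\beta^2\log\frac{\sqrt{8/e}\,\beta H}\omega+\frac{\beta^4}{12}-\frac{2\log a-\omega}{2H}.
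\]
The right side decreases in $\omega$ on $(0,2\beta^2H]$. This interval contains $\log a$, because $\beta^2\eta\ge\sqrt3$. Replacing $\omega$ by $\log a$ and using $g\ge0$, we see that \eqref{eq:uniform} implies \eqref{eq:criterion}. Finally, $\kappa\le H/4$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:radicals}]
(a). Here $n\ge21$. Take $H=\lfloor3n/5\rfloor\ge59n/105$, $\beta=2/3$ and $\eta=16.8$. The left side of \eqref{eq:uniform} exceeds $1.33$, and the right side is less than $1.30$. The resulting exponent is $3H/2\le9n/10$.

(b). Here $n\ge91$. Take $H=\lfloor(n+2)/4\rfloor\ge45n/182$, $\beta=3/4$ and $\eta=32$. The left side of \eqref{eq:uniform} exceeds $2.117$, and the right side is less than $2.107$. The resulting exponent is $2H\le n/2+1$.

(c). Let $\nu=n/\log a\ge46$. Take
\[
\eta=3\sqrt\nu,\qquad H=\lceil\eta\log a\rceil\le n,\qquad\beta=1-\varepsilon,\qquad\varepsilon=\frac2{\log(72\nu)}<\frac14.
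\]
Then $\eta>20$, so $\beta^5\eta^2\ge3$. Put $E=\log(\sqrt{8/e}\,\eta)$, so that $2E+1=\log(72\nu)$. Since $\beta^2\ge1-2\varepsilon$ and $\beta^2\log\beta\ge-\varepsilon$, the left side of \eqref{eq:uniform} is at least $E-\varepsilon(2E+1)=E-2$. The right side is at most
\[
\log\frac{2\nu}\eta+\frac1{40}=E-\log\bigl(4.5\sqrt{8/e}\bigr)+\frac1{40}<E-2.01.
\]
As $\sqrt{n\log a}\ge\sqrt{46}\,\log2>4.7$, the resulting exponent is at most
\[
\tfrac14\bigl(3\sqrt{n\log a}+1\bigr)\log(72\nu)\le0.81\sqrt{n\log a}\,\log(72\nu)\le\sqrt{n\log a}\,(\log\nu+3).
\]

(d). Part (a) covers $n\ge21$. For $n\in\{7,8,10,11,13,17,19\}$ we apply Proposition~\ref{prop:general} with $a=2$, $b=1$ and the parameters of Table~\ref{table}. In each row \eqref{eq:standing} holds. For the two composite values, $g_1=\frac15\log2$ when $n=8$, and $g_1=\frac1{49}\log2+\frac3{98}\log5$ when $n=10$.

\begin{table}[ht]
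\centering
\begin{tabular}{c|ccc|cc|c|c}
$n$&$H$&$\beta$&$\bar B$&$g\ge$&$\Phi\ge$&$\log\frac{2n}H+\frac{\log2}{2H}\le$&$\mu\le$\\ \hline
$7$&$3$&$0.792$&$1/3$&$0.517$&$1.144$&$1.656$&$6.411$\\
$8$&$5$&$0.69$&$3/2$&$0.206$&$1.039$&$1.233$&$7.742$\\
$10$&$7$&$0.64$&$3$&$0.118$&$0.999$&$1.100$&$9.524$\\
$11$&$5$&$0.725$&$4/5$&$0.392$&$1.176$&$1.551$&$8.728$\\
$13$&$5$&$0.75$&$2/3$&$0.473$&$1.279$&$1.718$&$9.600$\\
$17$&$7$&$0.71$&$9/8$&$0.388$&$1.286$&$1.630$&$11.823$\\
$19$&$7$&$0.72$&$1$&$0.435$&$1.330$&$1.742$&$12.245$
\end{tabular}
\caption{Effective exponents $\mu$ for $2^{r/n}$.}\label{table}
\end{table}

For $x/y$ near $\theta$ we have $|\theta^d-(x/y)^d|=O(|\theta-x/y|)$. Hence, if $\mu$ is an effective exponent for $\theta^d$, then every number greater than $d\mu$ is one for $\theta$. So the cases $n=14,16,20$ follow from the rows $n=7,8,10$. The cases $n=6,9,12,15,18$ follow in the same way from Theorem~\ref{thm:known}(b).
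\end{proof}

\section{Proof of Theorem \ref{thm:powers}}\label{sec:powers}

We may assume that $n$ is prime. If $n\mid m$, then $2^m=y^n$ for an integer $y\ne x$, and $|x^n-2^m|\ge y^{n-1}\ge2^{m/2}$. We therefore assume that $n\nmid m$, and treat large and small $n$ separately.

\subsection{Exponents greater than $10^4$}

Suppose that $m$ is large and $0<|x^n-2^m|\le2^{m/12}$. Then $x\ge3$ is not a power of $2$, we have $2^{m-1}\le x^n\le2^{m+1}$, and
\[
|n\log x-m\log2|\le2\cdot2^{-11m/12}.
\]
Moreover $n+m/\log x\le3n$. For $n>10^4$ we have $\log3n+0.38>10$ and $25.2(\log3n+0.38)^2\le n/2$. Theorem~\ref{thm:known}(c) now gives
\[
|n\log x-m\log2|\ge x^{-n/2}\ge2^{-(m+1)/2}.
\]
These inequalities bound $m$ by an absolute constant.

\subsection{The exponent $5$}

Theorem~\ref{thm:radicals} does not cover $\sqrt[5]2$. We use instead the proximity of $2^8$ and $3^5$, and apply Proposition~\ref{prop:restricted} with
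\[
a=256,\qquad b=243,\qquad n=5,\qquad\beta=0.708.
\]
Then $\omega=0.05211\ldots$, condition \eqref{eq:standing} holds, and
\[
\mu<4.567,\qquad\mathcal L>4.747,\qquad\Phi>2.149,\qquad P/\mu>1.5.
\]
Also $\bar B=1/2$, so $g=\frac16\log5+\frac2{45}>0.312$. The right side of \eqref{eq:restricted} is less than
\[
1.2040+0.9156+0.3081+0.0219<2.45,
\]
whereas $\Phi+g>2.46$. Hence the proposition applies.

Write $m=8r+5e$ with $1\le r\le4$, and put $y=2^e3^r$ and $\theta=(256/243)^{r/5}$. Then $2^m=(\theta y)^5$ and $1<\theta<2$. We have shown that \eqref{eq:exponent} holds with $\mu=4.567<55/12$ for all large $m$.

\subsection{The remaining exponents}

Let $n<10^4$ be a prime other than $5$. Write $m=ne+r$ with $0<r<n$, and put $y=2^e$ and $\theta=2^{r/n}$. For large $m$, inequality \eqref{eq:exponent} holds with the following values of $\mu$:
\begin{itemize}
\item $1.49$ for $n=2$ and $2.44$ for $n=3$, by Theorem~\ref{thm:known};
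\item the value in Table~\ref{table} for $7\le n\le19$;
\item $9n/10$ for $n\ge23$, by Theorem~\ref{thm:radicals}(a).
\end{itemize}
Each of these is less than $11n/12$.

Thus for every prime $n<10^4$, including $n=5$, we have $2^m=(\theta y)^n$ with $1<\theta<2$, and \eqref{eq:exponent} holds for large $m$ with some $\mu=\mu(n)<11n/12$. Consequently
\[
|x^n-2^m|\ge y^n\Bigl|\theta-\frac xy\Bigr|>y^{n-\mu}\ge2^{(m-n)(1-\mu/n)}>2^{m/12}
\]
for large $m$. Only finitely many pairs $(n,r)$ occur, and all the bounds are effective. This completes the proof of Theorem~\ref{thm:powers}.\qed

\section{Concluding remarks}\label{sec:remarks}

The constant $m_0$ is effective, but we have not computed it. The exponent $1/12$ is limited by the cases $n=5$ and $n=7$, and it is far from what Ridout's theorem gives ineffectively for each fixed $n$.

With unrestricted denominators, Theorem~\ref{thm:radicals}(d) and Theorem~\ref{thm:known}(b) leave two roots of $2$ of degree at least $3$ untreated, namely $\sqrt[4]2$ and $\sqrt[5]2$. For the latter, the criterion fails only narrowly. The choice $H=3$ and $\beta=11/15$ corresponds to Liouville's exponent $\mu=5$, and the two sides of \eqref{eq:criterion} are then about $1.25$ and $1.32$. Our argument loses something in Lemma~\ref{lem:szego}, which ignores the argument of $w$, and in Lemma~\ref{lem:gcd}, which gains nothing from the primes below $T$ that do not divide $n$. We do not know whether these losses can be recovered to the extent required.

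\begin{problem}
Show that $n-1/100$ is an effective exponent for $\sqrt[n]2$ when $n=4$ and when $n=5$.
\end{problem}

\end{document}
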